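\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts}
\newcommand{\de}{\partial}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\NA}{\mathrm{NA}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Smooth destabilizing geodesic rays]{Smooth solutions of homogeneous complex Monge-Amp\`ere equations and destabilizing geodesic rays}
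\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the weak geodesic ray of any K\"ahler test configuration can be approximated by smooth geodesic rays in the space of K\"ahler metrics, with convergence of the slope of the Mabuchi energy. As applications we show that every K-unstable K\"ahler manifold has a smooth destabilizing ray, and we prove the uniform version of Donaldson's geodesic stability conjecture with the smooth rays of its original formulation, for polarized manifolds and for K\"ahler manifolds without holomorphic vector fields. The main step is the construction of smooth solutions of maximal rank of the homogeneous complex Monge-Amp\`ere equation near the singular fiber of a normal crossings degeneration.
\end{abstract}
\maketitle

\section{Introduction}

Let $(X^n,\omega)$ be a compact connected K\"ahler manifold, and let $\cH$ be the space of smooth functions $\vp$ with $\omega_\vp=\omega+dd^c\vp>0$, where $dd^c=\frac{\ii}{2\pi}\de\ov{\de}$. A path $(\vp_t)_{t\geq 0}$ in $\cH$ is a \emph{smooth geodesic ray} if the function $\Phi(\cdot,\tau)=\vp_{-\log|\tau|^2}$ is smooth on $X\times\{0<|\tau|\leq 1\}$ and solves
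\begin{equation}\label{hcma}
(\omega+dd^c\Phi)^{n+1}=0.
\end{equation}
The Mabuchi energy $\cM$, whose critical points are the constant scalar curvature K\"ahler (cscK) metrics, is convex along such a ray. Donaldson \cite[Conjecture 12]{D1} conjectured that $[\omega]$ contains no cscK metric precisely when $\cM$ is strictly decreasing along some smooth geodesic ray.

Smooth rays have been available only in special situations, such as the presence of symmetries or of a degeneration with smooth central fiber (Arezzo-Tian \cite{AT}, see also Chen-Tang \cite{CT}). To a general test configuration Phong-Sturm \cite{PS1,PS2} attached a weak solution of \eqref{hcma}. Chu-Tosatti-Weinkove \cite{CTW} proved that it is locally $C^{1,1}$, and toric examples show that it need not be $C^2$ \cite{SZ}. Accordingly, Donaldson's conjecture has been proved only after enlarging the class of rays: by Chen-Cheng \cite{CC} for rays of finite energy, and in its uniform version by Darvas-Lu \cite{DL} for rays of potentials with bounded Laplacian.

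In this paper we show that smooth rays suffice for the uniform version. Every test configuration gives rise to smooth geodesic rays, provided that one is free to choose the initial metric and to change the asymptotic direction by an arbitrarily small amount.

Our basic result concerns arbitrary degenerations. Let $(\cX^{n+1},\Omega)$ be a connected K\"ahler manifold and $\pi:\cX\to\Delta$ a proper nonconstant holomorphic map to the unit disc. We assume that the set $E=\pi^{-1}(0)$ is a union of smooth hypersurfaces $E_i$ meeting transversally. Their multiplicities in the fiber are arbitrary. Fix a Hermitian metric $\Omega_{\log}$ on the logarithmic tangent bundle $T\cX(-\log E)$. In coordinates $(w,z)$ with $E=\{w_1\cdots w_k=0\}$, it is comparable to $\sum|dw_i/w_i|^2+|dz|^2$.

\begin{theorem}\label{mainthm}
For every $\ve>0$ there are constants $r_0,C>0$ and a smooth function $\psi$ on $\{0<|\pi|<r_0\}$ such that $\ti\Omega=\Omega+dd^c\psi$ is a K\"ahler form on each fiber of $\pi$, and
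\begin{equation}\label{main}
\ti\Omega^{n+1}=0,\qquad 0\leq\ti\Omega\leq C\,\Omega_{\log},\qquad |\psi|\leq\ve\,\big|\log|\pi|\big|+C.
\end{equation}
If a circle acts holomorphically on $\cX$ preserving $\Omega$ and $|\pi|$, then $\psi$ can be chosen invariant.
\end{theorem}

When $E$ is smooth, solutions of this kind are given by \cite{AT} and by the canonical tubular neighborhoods of Ross-Witt Nystr\"om \cite{RWN}. The content of Theorem \ref{mainthm} is that $E$ may have crossings.

We apply this to relatively K\"ahler test configurations $(\fX,\cA)$ in the sense of Sj\"ostr\"om Dyrefelt \cite{Dy} and Dervan-Ross \cite{DR}, which include the normal ample test configurations of a polarized manifold. The space $\fX$ may be singular. Write $\cJ$ for Aubin's functional, and $\cM^{\NA},\cJ^{\NA}$ for the intersection numbers corresponding to $\cM,\cJ$ (see Section \ref{sectgeo}). For a functional $\mathcal F$ and a ray $\vp$ we put
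$$\mathcal F\{\vp\}=\limsup_{t\to\infty}\mathcal F(\vp_t)/t.$$
For $\cM$ and $\cJ$ along a geodesic ray this is a limit, by convexity.

\begin{theorem}\label{thmgeo}
Let $(\fX,\cA)$ be a relatively K\"ahler test configuration for $(X,[\omega])$, and $\vp^{\fX}_t$ an associated weak geodesic ray. For every $\ve>0$ there are a smooth geodesic ray $\vp_t$ and a constant $C$ such that $\sup_X|\vp_t-\vp_t^{\fX}|\leq\ve t+C$ for all $t\geq 0$, and
$$|\cM\{\vp\}-\cM^{\NA}(\fX,\cA)|\leq\ve,\qquad |\cJ\{\vp\}-\cJ^{\NA}(\fX,\cA)|\leq\ve.$$
\end{theorem}

The term $\ve t$ cannot be removed, see Remark \ref{sharp}.

Next we turn to Donaldson's conjecture. Recall that $(X,[\omega])$ is K-unstable if $\cM^{\NA}<0$ for some test configuration. This is the case if some Donaldson-Futaki invariant is negative. Put $\cJ_{\rm red}(\vp)=\inf_\sigma\cJ(\sigma^*\omega_\vp)$, where $\sigma$ ranges over $\mathrm{Aut}^0(X)$.

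\begin{theorem}\label{thmstab}
Let $(X,\omega)$ be a compact connected K\"ahler manifold.
\begin{enumerate}
\item[(i)] If $(X,[\omega])$ is K-unstable, then there are a smooth geodesic ray $\vp_t$ and $c>0$ such that $\frac{d}{dt}\cM(\vp_t)\leq-c$ for all $t\geq0$.
\item[(ii)] Assume that $\mathrm{Aut}^0(X)$ is trivial, or that $[\omega]=c_1(L)$ for an ample line bundle $L$. Then $[\omega]$ contains a cscK metric if and only if there is $\delta>0$ such that
\begin{equation}\label{unif}
\cM\{\vp\}\geq\delta\,\cJ_{\rm red}\{\vp\}\quad\textrm{for every smooth geodesic ray }\vp.
\end{equation}
\end{enumerate}
\end{theorem}

Part (ii) combines Theorem \ref{thmgeo} with Trusiani's recent work \cite{T1,T2} on the uniform Yau-Tian-Donaldson conjecture. Part (i) and the first two theorems are independent of that work. In the polarized case we also show that smooth rays are dense among all finite energy rays with finite Mabuchi slope (Proposition \ref{dense}).

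Two aspects of \cite[Conjecture 12]{D1} are not covered. We do not prescribe the initial point of the ray. Also, if the class is K-semistable and has no cscK metric, then (ii) gives smooth rays of arbitrarily small normalized slope, but we do not obtain a single ray along which $\cM$ decreases.

We briefly describe the proof of Theorem \ref{mainthm}. Following Semmes \cite{Se} and Donaldson \cite{D2}, we view a solution as a family of holomorphic curves in the cotangent bundle. For one smooth hypersurface, the discs of \cite{RWN} bound the orbits of a Hamiltonian circle action. We show that $\Omega$ can be modified so that the components $E_i$ carry such actions \emph{which commute}. This is an overdetermined condition on $\Omega$. Its purely symplectic counterpart, with no holomorphic discs, is the regularization theorem of Tehrani-McLean-Zinger \cite{TMZ}. We achieve it by solving a complex Darboux problem in a class of maps with nonnegative Fourier spectrum, and we avoid a loss of derivatives with the device introduced by G\"unther \cite{Gu} for isometric embeddings. We then round the corners of a neighborhood of $E$ by a convex function of the Hamiltonians, as is done in symplectic topology \cite{Mc}. The characteristics of the resulting hypersurface bound holomorphic half-planes, and these are the leaves of our solution.

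\section{Proof of Theorem \ref{mainthm}}\label{sectmain}

Put $N=n+1$, and denote by $K$ the circle in the statement. If no action is given we let $K$ act trivially. Being connected, $K$ preserves each $E_i$.

On $\C^{2N}$ with coordinates $(x,p)$ define
$$\lambda=\sum p_a\,dx_a,\qquad\Theta=\frac{1}{2\pi\ii}\,d\lambda.$$
We also regard $\Theta$ as a skew-symmetric complex bilinear form on $\C^{2N}$. On the graph of a $(1,0)$ form $\alpha$, the form $\Theta$ restricts to $\frac{1}{2\pi\ii}d\alpha$. This has no $(0,2)$ part, it is real exactly when $\mathrm{Re}\,\alpha$ is closed, and it equals $dd^c\phi$ when $\alpha=\de\phi$.

Write $x=(w,z)\in\C^k\times\C^{N-k}$. An element $\zeta\in(\C^*)^k$ acts on $\C^{2N}$, preserving $\lambda$, by
$$\zeta(w,z,p_w,p_z)=(\zeta w,z,\zeta^{-1}p_w,p_z).$$
Suppose that the torus $T=(S^1)^k$ acts on a manifold $U$. For a smooth map $F:U\to\C^{2N}$ and a complex differential form $\alpha$ on $U$, set
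$$F_\zeta=\zeta^{-1}\circ F\circ\zeta,\qquad\alpha_\zeta=\zeta^*\alpha,\qquad\zeta\in T.$$
We call $F$ (or $\alpha$) \emph{admissible} if its Fourier series in $\zeta$ contains only nonnegative powers of each $\zeta_i$. Equivalently, $F_\zeta$ extends smoothly to $\zeta\in\ov\Delta^k$, holomorphically in $\zeta$. Admissibility can be tested one circle at a time, and one orbit at a time. It is preserved by sums, uniform limits, wedge products, and complex linear operators which commute with $T$. If $F$ and $V$ are admissible maps, then so are the forms $F^*\Theta$ and $\Theta(V,dF)$, and for $\zeta\in\ov\Delta^k$,
\begin{equation}\label{param}
(F^*\Theta)_\zeta=F_\zeta^*\Theta,\qquad\Theta(V,dF)_\zeta=\Theta(V_\zeta,dF_\zeta).
\end{equation}

\begin{defn}\label{good}
A smooth real function $\mu$, defined near a point $x_0\in E_i$ and vanishing on $E_i$, is \emph{good} at $x_0$ if the following hold.
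\begin{enumerate}
\item[(a)] The vector field $\xi$ given by $\iota_\xi\Omega=-d\mu$ generates an action of $\mathbb R/2\pi\mathbb Z$ near $x_0$, which fixes $E_i$ pointwise and has weight one on its normal bundle.
\item[(b)] In holomorphic coordinates $x=(w,z)\in\C\times\C^{N-1}$ with $E_i=\{w=0\}$, and for a local potential $\phi$ of $\Omega$, the map $F=(x,\de\phi/\de x)$ is admissible for this action near $x_0$.
\end{enumerate}
A \emph{system} near a compact $K$-invariant set $A\subset E$ consists of $K$-invariant functions $\mu_i$, defined near $A\cap E_i$ and good at each point of this set, such that $\mu_i$ and $\mu_j$ Poisson commute near $A\cap E_i\cap E_j$.
\end{defn}

Condition (b) does not depend on the choices. Indeed, if $\Xi$ is a change of coordinates preserving $\{w=0\}$, then $\zeta^{-1}\circ\Xi\circ\zeta$ extends across $\zeta=0$ to a holomorphic family of local biholomorphisms, and the new $F_\zeta$ is the old one composed with their cotangent lifts. Adding $2\,\mathrm{Re}\,h$ to $\phi$, with $h$ holomorphic, composes $F_\zeta$ with the translation of the fibers by $d(h\circ\zeta)$. Note also that a system near $A$ is a system near some compact invariant neighborhood of $A$ in $E$.

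Suppose that a system is defined at a point of $Z=E_1\cap\dots\cap E_k$, and take coordinates with $E_i=\{w_i=0\}$ for $i\leq k$. Then $\mu_1,\dots,\mu_k$ generate an action of $T$ for which $(x,\de\phi/\de x)$ is admissible. By (a), the $i$th circle acts trivially on $TE_i$ and by scalar multiplication on the complex line $TE_i^\perp$. These actions commute and the lines are distinct, so the lines are mutually orthogonal. Hence at this point we have an orthogonal splitting
\begin{equation}\label{split}
T\cX=TZ\oplus\C e_1\oplus\dots\oplus\C e_k,\qquad e_i=\de_{w_i}+c_i,\quad c_i\in TZ,
\end{equation}
where $\zeta\in T$ acts trivially on $TZ$ and multiplies $e_i$ by $\zeta_i$. It also follows from (a) that $\mu_i$ is comparable to the squared distance from $E_i$.

The key to Theorem \ref{mainthm} is the following result.

\begin{theorem}\label{thmsys}
There is a $K$-invariant function $u\in C^\infty_c(\cX)$ such that $\Omega+dd^cu$ is K\"ahler and admits a system near $E$.
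\end{theorem}

We first deduce Theorem \ref{mainthm} from it.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Absorbing $u$ into $\psi$, we may assume that $\Omega$ itself admits a system $(\mu_i)$ near $E$. Let $\xi_i$ be the corresponding vector fields.

\smallskip\noindent\emph{Step 1. Complexification of the local torus actions.}
Fix $x_0\in E$ and let $E_1,\dots,E_k$ be the components through it. Choose coordinates centered at $x_0$, on a polydisc contained in $\{|\pi|<1/2\}$, with $E_i=\{w_i=0\}$ and $\pi=w_1^{b_1}\cdots w_k^{b_k}$. Let $\phi$ be a bounded potential there. On a small $T$-invariant neighborhood $U$ of $x_0$ the map $F=(x,\de\phi/\de x)$ is admissible. Write $f_\zeta$ for the first component of $F_\zeta$. Since $T$ preserves $\Omega$, \eqref{param} gives
\begin{equation}\label{const}
F_\zeta^*\Theta=\Omega\quad\textrm{for all }\zeta\in\ov\Delta^k.
\end{equation}
By \eqref{split}, the differential of $f_\zeta$ at $x_0$ is the identity on $TZ$ and sends $e_i$ to $\de_{w_i}+\zeta_ic_i$. It is thus complex linear and invertible. After shrinking $U$, every $f_\zeta$ is a local diffeomorphism. Let $J_\zeta$ be the pullback by $f_\zeta$ of the complex structure. By \eqref{const} the real form $\Omega$ has no $(0,2)$ part for $J_\zeta$, so it is of type $(1,1)$. At $x_0$ the structure $J_\zeta$ is the original one. Shrinking $U$ again, we see that $\langle\cdot,\cdot\rangle_\zeta=\Omega(\cdot,J_\zeta\cdot)$ is a Riemannian metric and that
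\begin{equation}\label{metric}
|v|_\zeta\leq C|df_\zeta(v)|,\qquad\langle J_\zeta\xi_i,v\rangle_\zeta=-d\mu_i(v).
\end{equation}

For $\tau\in\C^k$ with $\mathrm{Re}\,\tau_i\geq0$, put $\zeta=e^{-\tau}$ and define
$$\hat F_\tau=(\hat f_\tau,\hat p_\tau)=\zeta\circ F_\zeta:U\to\C^{2N}.$$
If $U$ is small, $\hat f_\tau$ takes values in the coordinate polydisc. The map $\hat F_\tau$ is holomorphic in $\tau$, equals $F\circ e^{-\tau}$ for imaginary $\tau$, and satisfies $\hat F_\tau^*\Theta=\Omega$. Analytic continuation from imaginary $\tau$ gives
\begin{equation}\label{CR}
\de_{\tau_i}\hat F_\tau=\ii\,d\hat F_\tau(\xi_i),\qquad\de_{\tau_i}\hat f_\tau=d\hat f_\tau(J_\zeta\xi_i).
\end{equation}

The torus preserves each $E_j$, so the functions $w_j\circ f_\zeta-w_j$ vanish on $E_j$. Their differentials vanish at $x_0$, by the above formula for $df_\zeta$. The same holds for their $\zeta$-derivatives. Hence all of these are bounded by an arbitrarily small multiple of $|w_j|$ when $U$ is small. Since $\pi\circ\hat f_\tau=\prod_j(\zeta_j\,w_j\circ f_\zeta)^{b_j}$, we can arrange that $\hat f_\tau(U\setminus E)$ is disjoint from $E$ and that
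\begin{equation}\label{trans}
\big|\de_{\tau_i}\log(\pi\circ\hat f_\tau)+b_i\big|\leq\tfrac12\quad\textrm{on }U\setminus E.
\end{equation}
We may also assume that $F_\zeta$ and $dF_\zeta$ are bounded on $U$, and that $\ov U$ meets no other component of $E$. We fix a finite cover of $E$ by such sets $U$. In the rest of the proof, $C$ denotes constants which do not depend on the parameter $\eta$ introduced next.

\smallskip\noindent\emph{Step 2. The leaves.}
Let $\chi$ be a smooth convex function on $[0,\infty)$ with $\chi(0)=2$, with $\chi>0$ on $[0,1)$ and $\chi=0$ on $[1,\infty)$. For small $\eta>0$ define
$$\rho=\sum_i\chi(\mu_i/\eta),\qquad\nu_i=-\chi'(\mu_i/\eta)\geq0,\qquad\Sigma=\{\rho=1\},$$
where the $i$th terms are extended by zero away from $E_i$. If $\eta$ is small, then the support of $\rho$ is covered by our sets $U$, and on each of them only the indices $1,\dots,k$ occur. The set $\{\rho\geq1\}$ is a compact neighborhood of $E$, and $\Sigma$ is disjoint from $E$. On $\Sigma$ we have $\sum\nu_i>0$, so $\sum\nu_i\xi_i\neq0$ by \eqref{CR} and \eqref{trans}. As $d\rho=-\eta^{-1}\sum\nu_id\mu_i$, the set $\Sigma$ is a smooth hypersurface, and
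\begin{equation}\label{tangent}
\sum\nu_i\,d\mu_i(v)=0\quad\textrm{for }v\in T\Sigma.
\end{equation}

For $y\in\Sigma\cap U$ and $r\geq0$ define
$$\ti\Gamma(y,r)=\hat F_{r\nu(y)}(y),\qquad\Gamma(y,r)=\hat f_{r\nu(y)}(y).$$
The point $\Gamma(y,r)\in\cX\setminus E$ does not depend on the chart. Indeed, $s\mapsto\hat f_{s\nu(y)}(y)$ is a holomorphic map on the half-plane $\mathrm{Re}\,s\geq0$, and its boundary values are the flow line of $-\sum\nu_i\xi_i$ through $y$. Likewise, the covector
\begin{equation}\label{gamma}
\gamma=\hat p_{r\nu(y)}(y)\cdot dx-\de\phi\quad\textrm{at }\Gamma(y,r)
\end{equation}
does not depend on the chart or on $\phi$. This is because the difference of two such expressions is holomorphic on the half-plane, and both of them vanish on its boundary. By \eqref{trans},
\begin{equation}\label{decay}
\de_r\log|\pi\circ\Gamma|\leq-\tfrac12\sum\nu_i<0.
\end{equation}

We claim that $\Gamma$ is a diffeomorphism from $\Sigma\times[0,\infty)$ onto $\{\rho\geq1\}\setminus E$. Let $(v,a)\in T_y\Sigma\oplus\mathbb R$ be a tangent vector at $(y,r)$, and put $\tau=r\nu(y)$ and $\zeta=e^{-\tau}$. The derivative of $\tau_i$ in the direction $(v,a)$ is
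$$\dot\tau_i=a\nu_i-r\eta^{-1}\chi''(\mu_i/\eta)\,d\mu_i(v).$$
By \eqref{tangent}, for every $v'\in T_y\Sigma$,
\begin{equation}\label{sym}
\sum\dot\tau_i\,d\mu_i(v')=-r\eta^{-1}\sum\chi''(\mu_i/\eta)\,d\mu_i(v)\,d\mu_i(v').
\end{equation}
By \eqref{CR} we have
\begin{equation}\label{dG}
d\Gamma(v,a)=d\hat f_\tau(\hat v),\qquad\textrm{where }\hat v=v+\sum\dot\tau_iJ_\zeta\xi_i.
\end{equation}
Using \eqref{metric}, \eqref{sym} and the convexity of $\chi$, we find $\langle\hat v,v\rangle_\zeta\geq|v|^2_\zeta$, and hence
\begin{equation}\label{expand}
|v|_\zeta\leq|\hat v|_\zeta.
\end{equation}
If $d\Gamma(v,a)=0$, then $v=0$ by \eqref{expand}, and then $a=0$ by \eqref{decay}. Thus $\Gamma$ is a local diffeomorphism.

Now glue $\Sigma\times[0,\infty)$ to $\{\rho\leq1\}$ along $\Sigma$, and extend $\Gamma$ by the identity on $\{\rho\leq1\}$. At $r=0$ we have $\de_r\Gamma=\eta\nabla\rho$, so the extension is a local homeomorphism to $\cX\setminus E$. It is proper by \eqref{decay}, and is therefore a covering of this connected manifold. A point with $|\pi|>1/2$ has exactly one preimage. So the covering is a homeomorphism, which proves the claim.

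\smallskip\noindent\emph{Step 3. The solution.}
Extend $d\hat F_\tau$ and $\Omega$ complex linearly to complexified tangent vectors. By \eqref{CR},
$$d\ti\Gamma(v,a)=d\hat F_\tau\Big(v+\ii\sum\dot\tau_i\xi_i\Big).$$
Since $\hat F_\tau^*\Theta=\Omega$ and $\Omega(\xi_i,\xi_j)=0$, we obtain
\[
\begin{split}
\ti\Gamma^*\Theta\big((v,a),(v',a')\big)&=\Omega(v,v')-\ii\sum\dot\tau_i\,d\mu_i(v')+\ii\sum\dot\tau_i'\,d\mu_i(v)\\
&=\Omega(v,v'),
\end{split}
\]
because the right hand side of \eqref{sym} is symmetric in $v$ and $v'$.

By Step 2, \eqref{gamma} defines a smooth $(1,0)$ form $\gamma$ on $\{\rho\geq1\}\setminus E$, which vanishes at the points of $\Sigma$. The last computation says that $\ti\Omega:=\Omega+\frac{1}{2\pi\ii}d\gamma$ satisfies
\begin{equation}\label{pull}
\Gamma^*\ti\Omega=\mathrm{pr}^*(\Omega|_\Sigma),\qquad\mathrm{pr}:\Sigma\times[0,\infty)\to\Sigma.
\end{equation}
In particular $\ti\Omega$ is real, so $\mathrm{Re}\,\gamma$ is closed. There is then a unique smooth function $\psi$ with $\psi|_\Sigma=0$ and $d\psi=2\,\mathrm{Re}\,\gamma$. We have $\gamma=\de\psi$ and $\ti\Omega=\Omega+dd^c\psi$. The function $\psi$ is determined by $\Omega$, the $\mu_i$, $\chi$ and $\eta$, so it is $K$-invariant.

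By \eqref{pull}, the $(1,1)$ form $\ti\Omega$ has constant real rank $2n$. Thus $\ti\Omega^{n+1}=0$, and the kernel of $\ti\Omega$ is the complex line spanned by $\de_r\Gamma$. Along $\Sigma$ the form $\ti\Omega$ agrees with $\Omega$ on the complex hyperplane contained in $T\Sigma$, so it has $n$ positive eigenvalues there. Since the rank is constant, this persists for all $r$, and $\ti\Omega\geq0$. By \eqref{decay} the kernel is transverse to the fibers of $\pi$, and hence $\ti\Omega$ is positive definite on them.

\smallskip\noindent\emph{Step 4. The estimates.}
Let $Y=d\Gamma(v,a)$ and write $JY=d\Gamma(v',a')$, where $J$ is the complex structure of $\cX$. Then $\hat v'=J_\zeta\hat v$ by \eqref{dG}. Combining \eqref{pull}, \eqref{expand} and \eqref{metric},
$$\ti\Omega(Y,JY)=\Omega(v,v')\leq|\hat v|_\zeta^2\leq C|df_\zeta(\hat v)|^2=C\Big(\sum\frac{|dw_i(Y)|^2}{|\zeta_i|^2}+|dz(Y)|^2\Big).$$
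At the point $\Gamma(y,r)$ we have $|w_i|\leq C|\zeta_i|$, and so $\ti\Omega\leq C\Omega_{\log}$.

Finally, by \eqref{gamma} and \eqref{CR},
$$\de_r\big((\phi+\psi)\circ\Gamma\big)=2\,\mathrm{Re}\,\lambda(\de_r\ti\Gamma)=2\,\mathrm{Re}\Big(\ii\sum\nu_i\,(F_\zeta^*\lambda)(\xi_i)\Big).$$
The forms $F_\zeta^*\lambda$ are uniformly bounded. Where $\nu_i\neq0$ we have $\mu_i<\eta$, and hence $|\xi_i|\leq C\sqrt\eta$. By \eqref{decay}, the right hand side is therefore at most $-C\sqrt\eta\,\de_r\log|\pi\circ\Gamma|$ in absolute value. Integrating in $r$, and recalling that $\phi$ is bounded, we get
$$|\psi|\leq C\sqrt\eta\,\big|\log|\pi|\big|+C.$$
We now choose $\eta$ with $C\sqrt\eta\leq\ve$, and $r_0$ with $\{|\pi|\leq r_0\}\subset\{\rho>1\}$.
\end{proof}

The rest of this section is devoted to Theorem \ref{thmsys}. By a \emph{standard chart} we mean a $K$-invariant open subset of $\cX$, identified with $\{|w|<r\}\times U'\subset\C^k\times\C^{N-k}$, on which $K$ acts by diagonal unitary matrices, $E$ is given by $w_1\cdots w_k=0$, and $\Omega$ has a $K$-invariant potential.

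\begin{lemma}\label{chart}
A point $x_0$ which lies on exactly $k\geq1$ components of $E$ belongs to the subset $\{w=0\}$ of a standard chart.
\end{lemma}
\begin{proof}
Let $K_0$ be the stabilizer of $x_0$. The conormal lines of the $E_i$ at $x_0$ are $K_0$-invariant. Averaging against characters of $K_0$, we find coordinates $(w,z)$ centered at $x_0$ which are eigenfunctions of $K_0$, with $E_i=\{w_i=0\}$. If $K_0=K$ these are the required coordinates.

Otherwise $K_0$ is cyclic, of order $l$ say. The generator of $K$ is nonzero at $x_0$ and tangent to the $E_i$, so it is transverse to some hypersurface $S=\{z_a=0\}$. Denote the coordinates on $S$ by $y_j$, and let $a_j\in\mathbb Z$ represent their weights modulo $l$. The local complexified action $(s,y)\mapsto s\cdot y$, with $s$ in a thin annulus around $S^1$, identifies a neighborhood of the orbit of $x_0$ with a quotient by $K_0$. The functions $s^l$ and $s^{a_j}y_j$ descend to coordinates on this quotient, and $K$ acts diagonally in them.

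In both cases we can take $U'$ to be a polydisc, or the product of an annulus and a polydisc. The chart is then Stein with $H^2=0$, so $\Omega$ has a potential, which we average over $K$.
\end{proof}

In the next two lemmas all sets, functions and forms are $K$-invariant and all maps are $K$-equivariant. Each of our constructions preserves this. The torus $T$ acts linearly on $\C^N$, and $Z=\{w=0\}$. We write $O(|w|^j)$ for a smooth quantity vanishing to order at least $j$ along $Z$. We fix a smooth cutoff function $\beta$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$.

\begin{lemma}\label{darboux}
Let $A'\subset B'$ be compact subsets of $Z$. On a neighborhood of $B'$ in $\C^N$, let $F^0$ be an admissible map to $\C^{2N}$ and $\sigma$ a $T$-invariant symplectic form. Assume that $(F^0)^*\Theta=\sigma$ at the points of $Z$, and on a neighborhood of $A'$ in $\C^N$. Then there is an admissible map $F$ near $B'$ such that
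$$F^*\Theta=\sigma,\qquad F-F^0=O(|w|^2),\qquad F=F^0\ \textrm{ near }A'.$$
\end{lemma}
\begin{proof}
For maps $F,V$ to $\C^{2N}$ put $L_FV=\Theta(V,dF)$. Expanding, we have
\begin{equation}\label{var}
(F+V)^*\Theta=F^*\Theta+d\Big(L_FV+\tfrac12\Theta(V,dV)\Big).
\end{equation}
At each point $L_F$ is a complex linear map from $\C^{2N}$ to the space of complex covectors, which also has dimension $2N$. It is invertible wherever $F^*\Theta$ is nondegenerate. By \eqref{param}, along $Z$ we have $(F^0_\zeta)^*\Theta=\sigma$ for all $\zeta\in\ov\Delta^k$. So we can choose $r>0$ and a bounded neighborhood $U'$ of $B'$ in $Z$ such that all the maps $L_{F^0_\zeta}$ are invertible near the closure of $\{|w|<r\}\times U'$. By \eqref{param} again, $L_{F^0}^{-1}$ takes admissible $1$-forms to admissible maps there. Decreasing $r$, we may assume that $(F^0)^*\Theta=\sigma$ at all points with $z\in O$, where $O\subset U'$ is an open neighborhood of $A'$ in $Z$.

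We first solve the equation to infinite order along $Z$. The homotopy operator for the retraction $(w,z)\mapsto(tw,z)$ commutes with $T$. Applied to $(F^0)^*\Theta-\sigma$, it gives an admissible $1$-form $\alpha^0=O(|w|^2)$, vanishing for $z\in O$, with $(F^0)^*\Theta=\sigma+d\alpha^0$. Define
$$V_0=0,\qquad V_{j+1}=-L_{F^0}^{-1}\Big(\alpha^0+\tfrac12\Theta(V_j,dV_j)\Big).$$
These maps are admissible and vanish for $z\in O$. By induction $V_j=O(|w|^2)$ and $V_{j+1}-V_j=O(|w|^{j+2})$. If $\delta_j\to0$ fast enough, the series
$$V=\sum_{j\geq0}\beta(|w|/\delta_j)\,(V_{j+1}-V_j)$$
converges in $C^\infty$. Put $F^1=F^0+V$. By \eqref{var},
$$(F^1)^*\Theta=\sigma+d\alpha^1,\qquad\alpha^1=\alpha^0+L_{F^0}V+\tfrac12\Theta(V,dV).$$
The form $\alpha^1$ is admissible, vanishes to infinite order along $Z$, and vanishes for $z\in O$. Since $V=O(|w|^2)$, after decreasing $r$ the operator $L=L_{F^1}$ has the same invertibility properties as $L_{F^0}$.

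We now remove $\alpha^1$, adapting the argument of \cite{Gu}. Choose $\theta\in C_c^\infty(U')$ which vanishes near $A'$ and equals $1$ near $B'\setminus O$. For $0<\delta<r/2$ put
$$a=\theta(z)\,\beta(|w|/r)\,|w|^2,\qquad\alpha^\delta=\theta(z)\,\beta(|w|/\delta)\,|w|^{-2}\alpha^1.$$
Then $\alpha^\delta$ is smooth, admissible and compactly supported, it tends to zero in $C^\infty$ as $\delta\to0$, and $a\alpha^\delta=\alpha^1$ near $B'$. We look for $F$ in the form $F^1+aY$. Put $q=\frac12\Theta(Y,dY)$. Since $\Theta(Y,Y)=0$, \eqref{var} becomes
\begin{equation}\label{var2}
F^*\Theta=\sigma+d\big(\alpha^1+aLY+a^2q\big).
\end{equation}
Using the Euclidean metric on $\C^N$, define
$$R=(1+dd^*+d^*d)^{-1},\qquad P=d^*R,$$
so that $1=dP+Pd+R$. These operators are complex linear, and commute with translations and with unitary maps. We have
$$a^2q=d(a^2Pq)+a\big(a(Pdq+Rq)-2(Pq)\,da\big).$$
By \eqref{var2}, it follows that $F^*\Theta=\sigma+d(\alpha^1-a\alpha^\delta)$, which equals $\sigma$ near $B'$, provided that
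\begin{equation}\label{fixed}
Y=-\Lambda\Big(\alpha^\delta+a(Pdq+Rq)-2(Pq)\,da\Big).
\end{equation}
Here $\Lambda$ is $L^{-1}$ multiplied by a fixed $T$-invariant cutoff function which equals $1$ on $\{|w|\leq r\}\times\mathrm{supp}\,\theta$.

Write \eqref{fixed} as $Y=-\Lambda\alpha^\delta+Q(Y,Y)$, with $Q$ bilinear and independent of $\delta$. Let $s=N+2$, so that the Sobolev space $H^{s-1}(\C^N)$ is an algebra. If $Y,Y'\in H^s$, then both $\Theta(Y,dY')$ and its exterior derivative $\Theta(dY\wedge dY')$ lie in $H^{s-1}$. Since $P$ and $R$ map $H^{s-1}$ to $H^s$, the bilinear map $Q$ is bounded on $H^s$. For small $\delta$, iteration starting from $0$ therefore converges to a solution $Y$ which is small in $H^s$. Each iterate is admissible, and hence so is $Y$.

To see that $Y$ is smooth, note that its translate $Y^h=Y(\cdot+h)$ solves the same equation with $\Lambda,a,\alpha^\delta$ translated by $h\in\C^N$. These coefficients are smooth and compactly supported, so the equation on $H^s$ depends smoothly on $h$. Its linearization $1-Q(Y,\cdot)-Q(\cdot,Y)$ is invertible, since $Y$ is small. By the implicit function theorem, the continuous map $h\mapsto Y^h\in H^s$ is smooth near $0$. Thus $Y$ is smooth.

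Both $V$ and $aY$ are $O(|w|^2)$ and vanish near $A'$, which completes the proof.
\end{proof}

\begin{lemma}\label{extend}
Suppose that $\Omega$ admits a system near a compact set $A\subset E$. Let $B$ be a compact subset of $\{w=0\}$ in a standard chart. Then there is $u\in C_c^\infty(\cX)$ such that $\Omega+dd^cu$ is K\"ahler and admits a system near $A\cup B$.
\end{lemma}
\begin{proof}
We work in the chart, with a potential $\phi$. Along $Z$, let $e_i=\de_{w_i}+c_i(z)$ be the vector orthogonal to $Z$ with $c_i\in TZ$. Let $h_{i\ov j}(z)$ be the inner product of $e_i$ and $e_j$ for the Hermitian form $(\phi_{a\ov b})$.

We first arrange that $(h_{i\ov j})$ is diagonal near $B$. By \eqref{split} it is already diagonal near $A\cap Z$. Take $\theta\in C_c^\infty(U')$ with $0\leq\theta\leq1$ and $\theta=1$ near $B$, and put
$$u_0=-\theta(z)\sum_{i\neq j}h_{i\ov j}(z)\,w_i\ov w_j.$$
Along $Z$, adding $dd^cu_0$ to $\Omega$ leaves the vectors $e_i$ unchanged and replaces $h$ by $(1-\theta)h+\theta\,\mathrm{diag}(h)$. So $\Omega+dd^cu_0$ is positive near $Z$. Given $\delta>0$, choose a function $0\leq b\leq1$ of $|w|$, equal to $1$ near $0$ and to $0$ for $|w|\geq\delta$, with $|w||b'|+|w|^2|b''|\leq\delta$. A slowly varying function of $\log|w|$ will do. As $u_0=O(|w|^2)$,
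$$\Omega+dd^c(bu_0)=(1-b)\Omega+b(\Omega+dd^cu_0)+O(\delta).$$
For small $\delta$ this form is K\"ahler, and the support of $bu_0$ is disjoint from $A$. We replace $\Omega$ by this form. Fix a compact neighborhood $B'$ of $B$ in $Z$ near which $h$ is diagonal, and put $A'=A\cap B'$.

Next we construct an approximate solution. Near $A'$ the given system defines an action of $T$, which we write as $\zeta*x$. The map
$$\kappa(x)=\int_T\zeta^{-1}(\zeta*x)\,d\zeta$$
satisfies $\kappa(\zeta*x)=\zeta\kappa(x)$. It is the identity on $Z$, and by \eqref{split} its differential there is complex linear and sends $e_i$ to $\de_{w_i}$. Hence $\kappa^{-1}$ is defined near $A'$, and differs by $O(|w|^2)$ from
$$g_1(w,z)=\Big(w,\ z+\sum w_ic_i(z)\Big).$$
Using a cutoff function of $z$, we obtain a map $g=g_1+O(|w|^2)$ near $B'$ which equals $\kappa^{-1}$ near $A'$. Put
$$G=\big(g,\ (\de\phi/\de x)\circ g\big),\qquad\textrm{so that }G^*\Theta=g^*\Omega.$$
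Near $A'$ the map $G$ is admissible for the linear action, and $g^*\Omega$ is $T$-invariant.

Let $F^0$ be obtained from $G$ by discarding the Fourier modes of $G_\zeta$ which contain a negative power of some $\zeta_i$. It is smooth and admissible, and equals $G$ near $A'$. We claim that
\begin{equation}\label{jet}
F^0-G=O(|w|^2).
\end{equation}
The projection acts on the Taylor expansion in $(w,\ov w)$ one monomial at a time, so we must check that the terms of $G$ of degree at most one are admissible. This is clear for the component $g$. For $\phi_{z_a}\circ g$ the only inadmissible terms would be multiples of $\ov w_j$, and the coefficient of $\ov w_j$ is the inner product of $\de_{z_a}$ and $e_j$, which is zero. For $\phi_{w_i}\circ g$ they would be multiples of $\ov w_j$ with $j\neq i$. The coefficient here is the inner product of $\de_{w_i}$ and $e_j$, which is $h_{i\ov j}=0$. This proves \eqref{jet}.

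Let $\sigma$ be the average of $g^*\Omega$ over $T$. At the points of $Z$ the form $g^*\Omega$ is the direct sum of $\Omega|_Z$ and the diagonal form $h$, and is thus $T$-invariant. So $\sigma$ is symplectic near $B'$, and by \eqref{jet} we have $(F^0)^*\Theta=g^*\Omega=\sigma$ along $Z$. The same equalities hold near $A'$. Lemma \ref{darboux} now gives an admissible map $F=(f,p)$ near $B'$ with
$$F^*\Theta=\sigma,\qquad F-G=O(|w|^2),\qquad F=G\ \textrm{ near }A'.$$

The map $f$ is the identity on $Z$ and has invertible differential there, so it is a diffeomorphism near $B'$. The image of $F$ is then the graph of a $(1,0)$ form $\alpha$. We have $\alpha-\de\phi=O(|w|^2)$, and $\alpha=\de\phi$ near $A'$. Since $\sigma$ is real, $2\,\mathrm{Re}\,\alpha-d\phi$ is closed. Integrating it radially in $w$ gives a real function $u_1=O(|w|^3)$, vanishing near $A'$, with $\alpha=\de(\phi+u_1)$. Put
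$$u=\theta_1(z)\,\beta(|w|/\delta)\,u_1,$$
where $\theta_1$ is supported in $B'$ and equals $1$ near $B$. Then $\|u\|_{C^2}\leq C\delta$. For small $\delta$ the form $\Omega'=\Omega+dd^cu$ is K\"ahler, and $u$ vanishes near $A$. Near $B$ we have $f^*\Omega'=\sigma$.

It remains to produce the system. The action $f\circ\zeta\circ f^{-1}$ of $T$ preserves $\Omega'$ near $B$, and the map $(x,\de(\phi+u)/\de x)=F\circ f^{-1}$ is admissible for it. By admissibility, $w_i\circ f$ has only positive weights for the $i$th circle. It therefore vanishes on $\{w_i=0\}$, and its differential there is a multiple of $dw_i$. So the $i$th circle fixes $E_i$, with weight one on the normal bundle. Let $\mu_i'$ be its Hamiltonian, normalized to vanish on $E_i$. The functions $\mu_i'$ are good and Poisson commute. Near $A\cap B$ we have $f=\kappa^{-1}$ and $\Omega'=\Omega$, so there $\mu_i'=\mu_i$. Hence the two systems glue to a system near $A\cup B$.
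\end{proof}

\begin{proof}[Proof of Theorem \ref{thmsys}]
Let $E^{(k)}$ be the set of points lying on at least $k$ components of $E$. We use descending induction on $k$, starting from $E^{(N+1)}=\emptyset$. Suppose that we have a system near $E^{(k+1)}$, and hence near a compact invariant neighborhood $A$ of this set in $E$. The closure of $E^{(k)}\setminus A$ is compact, and each of its points lies on exactly $k$ components. By Lemma \ref{chart} it is covered by finitely many sets $B$ as in Lemma \ref{extend}. Applying that lemma to each of them in turn, we obtain a K\"ahler form with a system near $E^{(k)}$. The case $k=1$ is the theorem.
\end{proof}

\section{Smooth geodesic rays from test configurations}\label{sectgeo}

In this section we prove Theorem \ref{thmgeo}.

We begin by fixing notation. Let $V=\int_X\omega^n$, let $\Ric(\omega)=-dd^c\log\omega^n$, and put $\ov S=nV^{-1}\int_X\Ric(\omega)\wedge\omega^{n-1}$. For $\vp\in\cH$ define
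\[
\begin{split}
\cE(\vp)&=\frac{1}{(n+1)V}\sum_{j=0}^n\int_X\vp\,\omega_\vp^j\wedge\omega^{n-j},\\
\mathcal R(\vp)&=\frac1V\sum_{j=0}^{n-1}\int_X\vp\,\Ric(\omega)\wedge\omega_\vp^j\wedge\omega^{n-1-j}.
\end{split}
\]
Then $\cJ(\vp)=V^{-1}\int_X\vp\,\omega^n-\cE(\vp)$, and the Chen-Tian formula reads
\begin{equation}\label{chentian}
\cM(\vp)=\frac1V\int_X\log\Big(\frac{\omega_\vp^n}{\omega^n}\Big)\omega_\vp^n+\ov S\,\cE(\vp)-\mathcal R(\vp).
\end{equation}
The functionals $\cE$, $\mathcal R$ and $\cJ$ are Lipschitz for the sup norm on $\cH$.

A relatively K\"ahler test configuration consists of a normal compact K\"ahler space $\fX$ with a $\C^*$-action, an equivariant map $\pi:\fX\to\mathbb{CP}^1$ whose restriction over $\mathbb{CP}^1\setminus\{0\}$ is equivariantly identified with the product family with fiber $X$, and an invariant $(1,1)$ class $\cA$. The class restricts to the pullback of $[\omega]$ away from the central fiber $\fX_0$, and becomes K\"ahler after adding a class from $\mathbb{CP}^1$.

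Choose an equivariant resolution $\varpi:\ti\fX\to\fX$, given by blowups over $0$, such that $\ti\fX$ dominates $X\times\mathbb{CP}^1$ and its central fiber has simple normal crossings support $E$. Then $\varpi^*\cA=[\omega]+[D]$, for an $\mathbb R$-divisor $D$ supported on $E$ \cite{Dy}. Let $K^{\log}=K_{\ti\fX/\mathbb{CP}^1}+E-\ti\fX_0$. The following numbers do not depend on the resolution:
\[
\begin{split}
\cM^{\NA}(\fX,\cA)&=\frac{K^{\log}\cdot(\varpi^*\cA)^n}{V}+\ov S\,\frac{(\varpi^*\cA)^{n+1}}{(n+1)V},\\
\cJ^{\NA}(\fX,\cA)&=\frac{\varpi^*\cA\cdot[\omega]^n}{V}-\frac{(\varpi^*\cA)^{n+1}}{(n+1)V}.
\end{split}
\]
Let $\psi_D$ be an $S^1$-invariant function on $\ti\fX\setminus E$ such that $dd^c\psi_D$ differs from the current of integration along $D$ by a smooth form. We call a path of potentials \emph{compatible} with $\cA$ if the corresponding function $\Phi$ is such that $\Phi+\psi_D$ is bounded near $E$. The weak geodesic ray $\vp_t^\fX$ is compatible with $\cA$ by its construction \cite[Section 3]{CTW}, and this is the only property of it that we use.

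\begin{proof}[Proof of Theorem \ref{thmgeo}]
There is an effective divisor $D'$ supported on $E$ such that $\cA_\delta=\varpi^*\cA-\delta[D']$ is relatively K\"ahler for all small $\delta>0$. The numbers $\cM^{\NA}$ and $\cJ^{\NA}$ of $(\ti\fX,\cA_\delta)$ are polynomials in $\delta$, whose values at $\delta=0$ are those of $(\fX,\cA)$. Since $D'$ is bounded by a multiple of $\ti\fX_0$, paths compatible with $\cA_\delta$ and with $\cA$ differ by at most $C\delta t+O(1)$, where $C$ is independent of $\delta$. We may therefore assume that $\fX=\ti\fX$.

Let $\cX=\pi^{-1}(\Delta)$. By assumption there is an $S^1$-invariant K\"ahler form $\Omega$ on $\cX$ which on $X\times\Delta^*$ is given by $\Omega=\omega+dd^c\Phi^0$, where $\Phi^0$ is invariant and $\Phi^0+\psi_D$ extends smoothly to $\cX$. Let $\vp_t^0\in\cH$ be the restriction of $\Phi^0$ to the fiber $X_t=\pi^{-1}(e^{-t/2})$. The slope formulas of \cite{Dy} (see also \cite{BHJ,DR}) state that for such a path
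\begin{equation}\label{slopes}
\lim_{t\to\infty}\frac{\cM(\vp_t^0)}{t}=\cM^{\NA}(\fX,\cA),\qquad\lim_{t\to\infty}\frac{\cJ(\vp_t^0)}{t}=\cJ^{\NA}(\fX,\cA).
\end{equation}

Apply Theorem \ref{mainthm} with a small parameter $\ve'$, and let $\vp_t$ be the restriction of $\Phi^0+\psi$ to $X_t$. For $t\geq t_0$, with $t_0$ large, this is a smooth geodesic in $\cH$, and
\begin{equation}\label{close}
\sup_X|\vp_t-\vp_t^0|\leq\ve't+O(1).
\end{equation}
We claim that
\begin{equation}\label{compare}
|\cM(\vp_t)-\cM(\vp_t^0)|\leq C_0\sup_X|\vp_t-\vp_t^0|+O(\log t),
\end{equation}
where $C_0$ is independent of $\ve'$. By \eqref{chentian} it is enough to prove this for the entropy term.

Let $dV_t$ be the volume form of $\Omega_{\log}$ on $X_t$. In coordinates with $\pi=\prod w_i^{b_i}$ each $\log|w_i|$ ranges over an interval of length $O(t)$ on $X_t$, so $\int_{X_t}dV_t=O(t^n)$. Let $\vp$ denote either $\vp_t$ or $\vp_t^0$. In both cases $\omega_\vp^n\leq C\,dV_t$, by \eqref{main}. Together with Jensen's inequality this gives
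$$-n\log t-C\leq\frac1V\int_X\log\Big(\frac{\omega_\vp^n}{dV_t}\Big)\omega_\vp^n\leq C.$$
Hence, up to $O(\log t)$, the entropy term of $\vp$ equals $V^{-1}\int_Xv_t\,\omega_\vp^n$, where $v_t=\log(dV_t/\omega^n)$.

The kernel of $d\log\pi$ is a holomorphic subbundle of $T\cX(-\log E)$, which restricts to the tangent bundle of each $X_t$. Thus $\Ric(dV_t)$ is the restriction of a fixed smooth form on $\cX$, namely the first Chern form of this subbundle. The pullback of $\Ric(\omega)$ is also smooth on $\cX$. It follows that
$$\pm\,dd^cv_t\leq C_1\,\Omega|_{X_t}=C_1\,\omega_{\vp_t^0}\quad\textrm{for }t\geq1,$$
with $C_1$ independent of $t$ and $\ve'$. Integrating by parts,
\[
\begin{split}
\Big|\int_Xv_t\big(\omega_{\vp_t}^n-\omega_{\vp_t^0}^n\big)\Big|&=\Big|\sum_{j=0}^{n-1}\int_X(\vp_t-\vp_t^0)\,dd^cv_t\wedge\omega_{\vp_t}^j\wedge\omega_{\vp_t^0}^{n-1-j}\Big|\\
&\leq nC_1V\sup_X|\vp_t-\vp_t^0|,
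\end{split}
\]
which proves \eqref{compare}.

Now take $\ve'$ small and replace $\vp_t$ by $\vp_{t+t_0}$. The paths $\vp^0_{t+t_0}$, $\vp_t^0$ and $\vp_t^\fX$ are all compatible with $\cA$, and so they stay at bounded distance from each other. The theorem follows from \eqref{slopes}, \eqref{close}, \eqref{compare} and the Lipschitz property of $\cJ$.
\end{proof}

\begin{remark}\label{sharp}
In general no smooth geodesic ray stays at bounded distance from $\vp_t^\fX$. Let $X$ be a curve of area one, and $\fX$ the deformation to the normal cone of a point, with parameter $0<c<1$. The pushforward of $\omega_{\vp_0^\fX}$ by $\dot\vp_0^\fX$ is the Duistermaat-Heckman measure \cite{Hi}, which is the sum of $(1-c)\delta_0$ and Lebesgue measure on $[-c,0]$. Rays at bounded distance have the same pushforward measure, since it is determined by the growth rates of the distances $d_p(\vp_0,\vp_t-at)$ for $p\geq1$ and $a\in\mathbb R$ \cite{Da}. If $H=\dot\vp_0\leq0$ were smooth, then $|dH|^2\leq C|H|$. By the coarea formula and the isoperimetric inequality, the set $\{-s<H<0\}$ would have area at least $C^{-1}\sqrt s$ for small $s$. But its area is $s$.
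\end{remark}

\section{Geodesic stability}

In this section we prove Theorem \ref{thmstab}. We write $d_1$ for Darvas' distance \cite{Da} on the space of finite energy potentials, normalized so that $d_1(u,v)\leq\sup_X|u-v|$. The Mabuchi energy extends to this space as a lower semicontinuous functional. Both $\cM$ and the distance between two points moving along finite energy geodesics are convex in time \cite{BDL1}.

\begin{proposition}\label{dense}
Assume that $[\omega]=c_1(L)$. Let $\ell_t$ be a finite energy geodesic ray with $\ell_0\in\cH$ and $\cM\{\ell\}<\infty$. Then there are smooth geodesic rays $\vp^j_t$ such that
$$\lim_{j\to\infty}\ \limsup_{t\to\infty}\frac{d_1(\ell_t,\vp_t^j)}{t}=0,\qquad\lim_{j\to\infty}\cM\{\vp^j\}=\cM\{\ell\}.$$
\end{proposition}
\begin{proof}
We use three known results. First, by Li \cite{Li}, a ray with finite Mabuchi slope is maximal in the sense of \cite{BBJ}. That is, it is the ray attached to a non-Archimedean potential $\ell^{\NA}$ of finite energy. Moreover $\cM^{\NA}(\ell^{\NA})\leq\cM\{\ell\}$. Second, by Trusiani's solution of the regularization conjecture \cite[Corollary A]{T1}, the potential $\ell^{\NA}$ is a strong limit of the potentials of ample test configurations $\fX_j$, with $\cM^{\NA}(\fX_j)\to\cM^{\NA}(\ell^{\NA})$. Third, strong convergence of non-Archimedean potentials implies that the slopes at infinity of $d_1(\ell_t,\vp_t^{\fX_j})$ tend to zero \cite{BBJ,BJ}.

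Applying Theorem \ref{thmgeo} to $\fX_j$ with $\ve=1/j$, we obtain smooth rays $\vp^j$ which satisfy the first assertion, and with $\limsup_j\cM\{\vp^j\}\leq\cM\{\ell\}$.

For the opposite inequality choose $t_j\to\infty$ so that $d_1(\ell_{t_j},\vp^j_{t_j})/t_j\to0$ and $\cM(\vp^j_{t_j})\leq(\cM\{\vp^j\}+1/j)t_j$. Consider the geodesic segment from $\ell_0$ to $\vp^j_{t_j}$, parametrized by $[0,t_j]$. By convexity of $d_1$, its value at a fixed time $t$ converges to $\ell_t$. Convexity and lower semicontinuity of $\cM$ then give $\cM(\ell_t)\leq\cM(\ell_0)+t\liminf_j\cM\{\vp^j\}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstab}]
For (i), apply Theorem \ref{thmgeo} to a test configuration with $\cM^{\NA}<0$. We obtain a smooth geodesic ray with $\cM\{\vp\}<0$, and by convexity $\frac{d}{dt}\cM(\vp_t)\leq\cM\{\vp\}$ for all $t$.

For (ii), suppose first that $[\omega]$ contains a cscK metric. By Berman-Darvas-Lu \cite{BDL2} there are $\delta,C>0$ with $\cM\geq\delta\cJ_{\rm red}-C$ on $\cH$, and \eqref{unif} follows.

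Conversely, assume \eqref{unif}. If $\mathrm{Aut}^0(X)$ is trivial, then $\cJ_{\rm red}=\cJ$. Letting $\ve\to0$ in Theorem \ref{thmgeo}, we see that $\cM^{\NA}\geq\delta\cJ^{\NA}$ for every relatively K\"ahler test configuration. Thus $(X,[\omega])$ is uniformly K-stable, and by Trusiani \cite[Theorem A]{T2} the class contains a cscK metric.

Finally let $[\omega]=c_1(L)$. The group $\mathrm{Aut}^0(X)$ acts by $d_1$-isometries on the potentials normalized by $\cE=0$. Let $\mathcal D(u)$ be the $d_1$-distance from $u-\cE(u)$ to the orbit of $0$. The functional $\mathcal D$ is Lipschitz for $d_1$, and $\mathcal D\leq C\cJ_{\rm red}+C$ by \cite{DaR}. Hence \eqref{unif} implies that $\cM\{\vp\}\geq C^{-1}\delta\,\mathcal D\{\vp\}$ for all smooth geodesic rays. By Proposition \ref{dense}, the same inequality holds for all finite energy geodesic rays starting from $0$. By the geodesic stability theorem of Chen-Cheng \cite{CC}, in the uniform form given in \cite{DL}, this inequality implies that $[\omega]$ contains a cscK metric.
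\end{proof}

\end{document}
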